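\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{question}[prop]{Question}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newcommand{\del}{\partial}
\newcommand{\N}{\nabla}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mc}{\mathcal}
\newcommand{\LL}{\mathcal L}
\newcommand{\p}{\mathbf p}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Global uniqueness of generalized K\"ahler-Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
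We prove that compact steady generalized K\"ahler-Ricci solitons are unique in their generalized K\"ahler class up to automorphisms, in all dimensions and with no hypothesis on the Poisson tensor or on symmetry. The same holds for steady pluriclosed solitons in an Aeppli class. The main tool is a functional of two pluriclosed metrics, built from areas of holomorphic annuli, which does not increase along pluriclosed flow. As an application we show that on diagonal Hopf surfaces the flow converges to the soliton from arbitrary initial data.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{steady generalized Ricci soliton} consists of a Riemannian metric $g$, a closed three-form $H$ and a function $f$ such that
\begin{equation}\label{soliton}
\Rc-\tfrac14H^2+\N^2f=0,\qquad d^*H+i_{\N f}H=0.
\end{equation}
If $g$ is Hermitian for a complex structure $J$ and $H=\pm d^c\omega$, we speak of a \emph{pluriclosed soliton}. These are self-similar solutions of pluriclosed flow \cite{ST1,ST2}, and they include the Bismut Hermitian-Einstein metrics \cite{GJS}. If $g$ is also Hermitian for a second complex structure $I$ with $d^c_I\omega_I=-d^c_J\omega_J$, then $(g,I,J)$ is generalized K\"ahler (GK), and the soliton is a \emph{generalized K\"ahler-Ricci soliton} (GKRS). Throughout, $M^{2n}$ is compact and connected, and solitons are steady.

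In K\"ahler geometry, Calabi-Yau metrics are unique in their K\"ahler class, and shrinking solitons are unique up to automorphisms \cite{TZ}. For GKRS the corresponding question was taken up by Apostolov, Streets and Ustinovskiy. They proved \cite[Theorem 1.1]{ASU} that a \emph{path} of \emph{log-nondegenerate} GKRS in a \emph{torus-invariant} generalized K\"ahler class is constant, and used this to classify GKRS on surfaces. Their functional is convex along Hamiltonian one-parameter groups. Such paths need not join two given structures, so the method does not compare solitons which are far apart.

Since then, global uniqueness has been obtained on special backgrounds. It is known for generalized Calabi-Yau geometries \cite{AFSU} and on K\"ahler manifolds \cite{S19,S26}, where the solitons are K\"ahler. It follows from convergence of the flow on Bismut flat manifolds \cite{GJS,Bar,Lau,BF}. Zhang and Zhou \cite{ZZ} proved it for all pluriclosed solitons on surfaces, by producing enough symmetry to reduce to an ODE. In general dimension Lee \cite{Lee1,Lee2} obtained linear stability and local results. Meanwhile new examples have appeared in dimension three \cite{ALL,PR}. The goal of this paper is to prove uniqueness in general.

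\begin{thm}[Uniqueness of GKRS]\label{t:GK}
Let $(g_0,I_0,J)$ and $(g_1,I_1,J)$ be GKRS on $M$ in the same generalized K\"ahler class. Then there is $\gamma\in\Aut^0(M,J)$, preserving the Poisson tensor, such that $(g_1,I_1)=\gamma^*(g_0,I_0)$.
\end{thm}

The class may be the full orbit of the Hamiltonian flow construction of \cite{ASU}, or the larger class of \cite{GS} recalled in \S\ref{s:GK}. For paths in the invariant class we also recover the exact conclusion of \cite[Theorem 1.1]{ASU}, without log-nondegeneracy (Proposition \ref{p:rigid}). At the level of metrics, the second complex structure is not needed.

\begin{thm}[Uniqueness of pluriclosed solitons]\label{t:PC}
Let $\omega_0,\omega_1$ be pluriclosed solitons on $(M,J)$ with the same Aeppli class. Then $\omega_1=\gamma^*\omega_0$ for some $\gamma\in\Aut^0(M,J)$.
\end{thm}

In particular, an Aeppli class contains at most one Bismut Hermitian-Einstein metric up to automorphisms. The automorphism cannot be omitted in Theorem \ref{t:PC}, as one sees by pulling back the standard Hopf metric by $(z_1,z_2)\mapsto(2z_1,z_2)$.

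Our application concerns the expectation, recorded in \cite[Remark 1.3]{ASU}, that the solitons on Hopf surfaces are global attractors. This was known for standard Hopf surfaces \cite{GJS} and for maximally symmetric initial data \cite{SU1}. A Hopf surface finitely covered by a diagonal one carries a soliton \cite{S19}, and no other non-K\"ahler surface does \cite{ZZ}.

\begin{thm}[Convergence on Hopf surfaces]\label{t:Hopf}
Let $(M,J)$ be finitely covered by a diagonal Hopf surface. Then pluriclosed flow $\omega_t$ with arbitrary initial data exists for all $t\geq0$. Moreover $\phi_{-t}^*\omega_t$ converges smoothly to a soliton, where $\phi_t$ is a one-parameter group of automorphisms.
\end{thm}

The difference of two cohomologous pluriclosed metrics has no scalar potential, so the classical maximum principle is unavailable. We apply the maximum principle instead on a space of holomorphic annuli in $M$. On this space the area satisfies a heat equation along pluriclosed flow, up to an error which vanishes for thin annuli. This gives a contraction principle for any two cohomologous solutions (Theorem \ref{t:contraction}). Convexity of the Aeppli class then converts linear stability of one soliton into global uniqueness. No long-time existence theorem is needed.

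Two devices in the proof are borrowed. Holomorphic frames which are unitary along the boundary come from Donaldson's work \cite{D1,D2}. Gaining regularity by varying a monotone parameter is in the spirit of Struwe's monotonicity trick \cite{Str}.

\section{Background}

Write $\omega=\ii g_{i\bar j}dz^i\wedge d\bar z^j$, $d^c=\ii(\bar\del-\del)$ and $H=d^c\omega$. The Chern torsion and the Lee form are
\[
T_{ij\bar k}=\del_ig_{j\bar k}-\del_jg_{i\bar k}=H_{ij\bar k},\qquad \theta_i=g^{j\bar k}T_{ij\bar k}.
\]
The Bismut connection is $\N^B=\N-\frac12g^{-1}H$, and we set $D=\N+\frac12g^{-1}H$. The Bismut-Ricci form is locally
\[
\rho_B=-2d\Im\kappa,\qquad \kappa=\tfrac12\del\log\det g-\theta^{1,0}.
\]
Pluriclosed flow is the equation $\del_t\omega=-\rho_B^{1,1}$. It is equivalent to a strictly parabolic system \cite{ST1}. For two metrics, $b(\omega_0,\omega_1):=2\Im(\kappa_1-\kappa_0)$ is a global one-form, and $db=\rho_B(\omega_0)-\rho_B(\omega_1)$.

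Two pluriclosed metrics have the same Aeppli class if $\omega_1-\omega_0=(da)^{1,1}$ for a real one-form $a$. If $a=2\Im\alpha$ with $\alpha$ of type $(1,0)$, then
\begin{equation}\label{da}
(da)_{i\bar j}=\ii(\del_{\bar j}\alpha_i+\del_i\bar\alpha_{\bar j}),\qquad (da)_{ij}=-\ii\beta_{ij},\quad \beta_{ij}:=\del_i\alpha_j-\del_j\alpha_i.
\end{equation}

For a two-form $K$ define the endomorphism $k$ by $g(kX,W)=K(X,W)$. Since $\LL_Yg$ is twice the symmetric part of $\N^BY$, a real holomorphic vector field $Y$ satisfies
\begin{equation}\label{LY}
\N^BY=-\tfrac12Jk\quad\Longrightarrow\quad\LL_Y\omega=K^{1,1}.
\end{equation}
Since $[Y,X]=D_YX-\N^B_XY$, every vector field $Y$ and $D$-parallel endomorphism $S$ satisfy
\begin{equation}\label{LS}
\LL_YS=-[\N^BY,S].
\end{equation}
We use two observations of Bismut \cite{Bis}. First, when $dH=0$ the curvatures obey
\begin{equation}\label{pair}
R^B(X,Y,Z,W)=R^D(Z,W,X,Y).
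\end{equation}
Second, for $X\in T^{1,0}$ and $\xi\in\Lambda^{1,0}$,
\begin{equation}\label{Dbar}
D^{0,1}(X+\xi^\sharp)=0\quad\Longleftrightarrow\quad\bar\del X=0,\quad \del_{\bar j}\xi_k+X^iT_{ik\bar j}=0.
\end{equation}

\begin{lemma}\label{l:soliton}
Let $(\omega,f)$ be a pluriclosed soliton and $V=\frac12(\theta^\sharp-\N f)$. Then:
\begin{enumerate}
\item $V$ is real holomorphic, $JV$ is Killing, and $\LL_V\omega=\rho_B^{1,1}$.
\item $\N^BV=-\frac12Jk$ for $K=\rho_B$.
\item Every holomorphic Killing field preserves $f$ and commutes with $V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Item (1) is \cite[Proposition 4.1]{SU2}; see also \cite[\S2.1]{ABSU}. Since $JV$ is Killing, $K=2\N^B(JV)^\flat$ is a two-form, and $K^{1,1}=\rho_B^{1,1}$ by \eqref{LY}. As $V$ is holomorphic,
\[
\N^B_iV_j=T_{ij}^pV_p=\del_iV_j-\del_jV_i.
\]
Hence $K_{ij}=-\ii(\del_i\theta_j-\del_j\theta_i)=(\rho_B)_{ij}$, proving (2). A holomorphic Killing field $Z$ preserves $H$ and $\theta$. By \eqref{soliton}, $\N^2(Zf)=0$. So $Zf$ is constant, and it vanishes at a maximum of $f$.
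\end{proof}

Say that a Hermitian metric $g$ on $M$ \emph{has $C$-charts} if each point of the universal cover is the center of a holomorphic coordinate unit ball on which $C^{-1}g_{\C^n}\le g\le Cg_{\C^n}$. Let $\Delta_r\subset\C$ be the disc of radius $r$. We recall a standard estimate \cite{Gro}, with its proof, to display the dependence of the constants.

\begin{lemma}\label{l:eps}
Suppose $g$ has $C$-charts. There are $\epsilon_0,C'$ depending only on $C$ such that a holomorphic map $u:\Delta_r\to M$ of area $E\le\epsilon_0$ satisfies $|u'(0)|^2\le C'E/r^2$. A holomorphic map of finite area from a punctured disc extends over the puncture.
\end{lemma}
\begin{proof}
Lift $u$ to the universal cover. By Cauchy-Schwarz, some circle of radius $r'\in(r/2,r)$ has an image of length $O(\sqrt E)$. If a point of $u(\Delta_{r'})$ is at distance $s$ from this curve, Lelong's inequality in a chart gives $E\ge c\min(s,1)^2$. So $u(\Delta_{r'})$ has diameter $O(\sqrt E)$, and Cauchy's estimate applies. The same argument in $M$, on annuli bounded by short circles around a puncture, shows that $u$ has a limit there.
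\end{proof}

\section{Holomorphic annuli and the contraction principle}

\subsection{The area functional}

Let $A_\ell=\{\zeta=x+\ii y:\ 0<x<\ell,\ y\in\R/\Z\}$. A \emph{triple} $\p=(\omega_0,\omega_1,a)$ consists of two pluriclosed metrics and a real one-form with $\omega_1-\omega_0=(da)^{1,1}$.

\begin{defn}
For a holomorphic map $u:A_\ell\to M$ of finite area, and $0<c<\ell$, set
\[
\mc A_\p(u)=\int_{\{x<c\}}u^*\omega_0+\int_{\{x>c\}}u^*\omega_1+\int_{\{x=c\}}u^*a,
\qquad
\Lambda(\p)=\sup_{\ell,u}\big(-\ell\mc A_\p(u)\big).
\]
\end{defn}

The circle is oriented by $\del_y$. By Stokes' theorem it can be replaced by any embedded loop homotopic to it. So $\mc A_\p$ is independent of $c$ and conformally invariant. Replacing $u$ by $\zeta\mapsto u(m\zeta)$ on $A_{\ell/m}$ does not change $\ell\mc A_\p(u)$. Also $\Lambda$ is unchanged by adding an exact form to $a$, by pulling back by an automorphism, and by passing to $(\omega_1,\omega_0,-a)$.

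\begin{lemma}\label{l:basic}
\begin{enumerate}
\item $\Lambda$ is finite and locally Lipschitz in the $C^0$ norm of $\p$.
\item $\Lambda(\p)\ge0$, with equality if and only if $a$ is exact.
\item For $0\le\epsilon\le1$ we have $\Lambda(\omega_0+\epsilon(da)^{1,1},\omega_1,(1-\epsilon)a)\le(1-\epsilon)\Lambda(\p)$.
\item If $g_0,g_1$ have $C$-charts and $\Lambda(\p)\le C$, then $C'^{-1}g_0\le g_1\le C'g_0$ with $C'=C'(C)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $E$ be the area of $u$ in a fixed metric. Averaging over $c$ gives
\begin{equation}\label{coercive}
\ell\mc A_\p(u)=\ell\int u^*\omega_{x/\ell}+\int dx\wedge u^*a\ \ge\ C^{-1}\ell E-C\sqrt{\ell E},
\end{equation}
where $\omega_s=(1-s)\omega_0+s\omega_1$. Constant maps give $\Lambda\ge0$, so only maps with $\ell E\le C$ matter in the supremum. On these the middle expression is uniformly Lipschitz in $\p$. This proves (1).

If $a$ is exact, then $\mc A_\p(u)$ is an area and $\Lambda=0$. Otherwise $a$ has negative integral on some loop, which we may take real analytic. The loop extends holomorphically to an annulus, and $\mc A_\p<0$ on a thin enough subannulus. This proves (2). The functional of the triple in (3) is $(1-\epsilon)\mc A_\p(u)+\epsilon\int u^*\omega_1$, which proves (3).

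For (4), restrict a holomorphic disc $u:\Delta_\varrho\to M$ to $\{r<|z|<\varrho\}$. Stokes' theorem gives
\[
\int_{\Delta_r}u^*\omega_0\le\int_{\Delta_\varrho}u^*\omega_1+\frac{2\pi\Lambda(\p)}{\log(\varrho/r)}.
\]
Take for $u$ a linear disc through the center of a chart for $g_1$. Choose $\varrho$, and then $r$, so that the right side is at most $\epsilon_0$. Lemma \ref{l:eps} gives $g_0\le C'g_1$. The other bound is symmetric.
\end{proof}

\subsection{Second variation}

Let $\mc A^\delta$ denote the functional of the restriction to $\{\delta<x<\ell-\delta\}$. For a section $w$ of $u^*T^{1,0}M$ put $|w|^2=g_{i\bar j}w^i\bar w^j$ and
\[
B_g(w;x)=\Re\int_0^1\Big(\del_\zeta|w|^2+2T(w,u',\bar w)\Big)(x+\ii y)\,dy.
\]

\begin{lemma}\label{l:levi}
If $u_\tau(\zeta)$ is holomorphic in $(\zeta,\tau)$ and $w=\del_\tau u$, then
\[
\del_\tau\del_{\bar\tau}\mc A^\delta_\p(u_\tau)=B_{g_1}(w;\ell-\delta)-B_{g_0}(w;\delta).
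\]
\end{lemma}
\begin{proof}
Pull all tensors back to the $(\zeta,\tau)$ space. There $B_g=\Re\int(2\del_\tau g_{\zeta\bar\tau}-\del_\zeta g_{\tau\bar\tau})\,dy$, and the pluriclosed condition reads
\[
\del_\tau\del_{\bar\tau}g_{\zeta\bar\zeta}=\Re\,\del_{\bar\zeta}\big(2\del_\tau g_{\zeta\bar\tau}-\del_\zeta g_{\tau\bar\tau}\big).
\]
Since $u^*\omega=2g_{\zeta\bar\zeta}\,dx\wedge dy$, applying $\del_\tau\del_{\bar\tau}$ to the area of $\{x_0<x<x_1\}$ gives $B_g(w;x_1)-B_g(w;x_0)$. It remains to cancel the terms at $x=c$. By \eqref{da}, the integrand of $B_{g_1}-B_{g_0}$ is
\[
2\del_\tau\del_{\bar\tau}\alpha_\zeta+\del_\zeta\big(\del_\tau\bar\alpha_{\bar\tau}-\del_{\bar\tau}\alpha_\tau\big).
\]
The bracket is imaginary, so the real part of the second term is a $y$-derivative. Thus
\[
B_{g_1}(w;c)-B_{g_0}(w;c)=\del_\tau\del_{\bar\tau}\,2\Re\int\alpha_\zeta\,dy=\del_\tau\del_{\bar\tau}\int_{\{x=c\}}u^*a.\qedhere
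\]
\end{proof}

We now construct the directions in which to vary $u$. Write $d(\zeta)=\min(x,\ell-x)$.

\begin{lemma}\label{l:frame}
Let $u:A_\ell\to M$ be holomorphic and Lipschitz. On the universal cover of $A_\ell$ there is a Lipschitz holomorphic frame $v_1,\dots,v_n$ of $u^*T^{1,0}M$ such that
\[
v_j(\zeta+\ii)=e^{-\ii\lambda_j}v_j(\zeta),\qquad\lambda_j\in[0,2\pi).
\]
Its Gram matrix is $\mathrm{Id}+O(d)$, for $g_0$ near $x=0$ and for $g_1$ near $x=\ell$.
\end{lemma}
\begin{proof}
Give the bundle the metric $h=(1-x/\ell)g_0+(x/\ell)g_1$. Its curvature is bounded, because $u'$ is bounded and $u_{\zeta\bar\zeta}=0$. By Donaldson's theorem \cite[Theorem 1]{D1}, a Hermitian metric on a holomorphic bundle, given along the boundary of a compact bordered Riemann surface, extends to a metric with flat Chern connection. Let $h_\delta$ be this extension of $h$ from the boundary of $\{\delta\le x\le\ell-\delta\}$.

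The logarithm of the largest eigenvalue of $h^{-1}h_\delta$, and likewise of $h_\delta^{-1}h$, has Laplacian at least $-C$ in the barrier sense. Here $C$ depends only on the curvature of $h$. The maximum principle gives
\[
e^{-Cx(\ell-x)}h\le h_\delta\le e^{Cx(\ell-x)}h.
\]
Choose $h_\delta$-parallel unitary frames diagonalizing the monodromy. They are holomorphic and bounded, so a subsequence converges as $\delta\to0$. The limit has all the stated properties except possibly the Lipschitz bound.

For this bound, work on the disc of radius $r=d(\zeta_0)/2$ about a point $\zeta_0$ near the boundary. Use coordinates on $M$, from a finite atlas up to a bounded linear change, in which $h(\zeta_0)=\mathrm{Id}$. On the disc $h=\mathrm{Id}+O(r)$. So the matrix $v=\sum_m M_m((\zeta-\zeta_0)/r)^m$ of the frame satisfies $v^*v=\mathrm{Id}+O(r)$. Comparing the mean over the boundary circle with the value at the center gives $\sum_{m\ge1}|M_m|^2=O(r)$. The first Fourier coefficient gives
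\[
M_0^*M_1+\sum_{m\ge1}M_m^*M_{m+1}=O(r).
\]
Hence $M_1=O(r)$, that is, $v'(\zeta_0)=O(1)$.
\end{proof}

A family $\p_t=(\omega_0(t),\omega_1(t),a(t))$ is a \emph{flow of triples} if both metrics solve pluriclosed flow and $\del_ta=b(\omega_0,\omega_1)$.

\begin{prop}\label{p:heat}
Let $\p_t$ be a flow of triples. Suppose a Lipschitz map $u$ minimizes $\mc A_{\p_t}$ on $A_\ell$ at some time. Then at that time $\del_t\mc A_{\p_t}(u)\ge-8\pi^2n\ell$.
\end{prop}
\begin{proof}
By Forstneri\v c \cite[Theorem 1.1]{For}, the holomorphic maps $A_\ell\to M$ of class $C^{0,3/4}$ up to the boundary form a complex Banach manifold. Its tangent space at $u$ consists of the holomorphic sections of $u^*T^{1,0}M$ of the same class. So any Lipschitz holomorphic section $w$ is tangent to a holomorphic family $u_\tau$. By Cauchy's estimates, the area density of $u_\tau$ and its $\tau$-derivatives are $O(d^{-1/2})$, which is integrable. Minimality and Lemma \ref{l:levi} give
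\begin{equation}\label{levipos}
0\le\del_\tau\del_{\bar\tau}\mc A(u_\tau)\big|_{\tau=0}=\lim_{\delta\to0}\big(B_{g_1}(w;\ell-\delta)-B_{g_0}(w;\delta)\big).
\end{equation}

Take the frame of Lemma \ref{l:frame} and set
\[
P_g(x)=\Re\int_0^1\Big(\del_\zeta\log\det\big(g(v_j,\bar v_k)\big)-2\theta(u')\Big)dy.
\]
This is the integral over the circle of a primitive of $-u^*\rho_B$. The two primitives, for $g_1$ and $g_0$, differ by $u^*b$. Hence
\begin{equation}\label{timeder}
\del_t\mc A(u)=\lim_{\delta\to0}\big(P_{g_1}(\ell-\delta)-P_{g_0}(\delta)\big).
\end{equation}
On these two circles the Gram matrix is $\mathrm{Id}+O(\delta)$ and has bounded derivative. Since $g^{k\bar l}T_{ki\bar l}=-\theta_i$, we obtain
\begin{equation}\label{trace}
\sum_jB_g(v_j;x)=P_g(x)+O(\delta),\qquad B_g(v_j;x)=O(1).
\end{equation}

The $v_j$ are multivalued, but $w_j^+=e^{\lambda_j\zeta}v_j$ and $w_j^-=e^{(\lambda_j-2\pi)\zeta}v_j$ are single valued. Choose $p_j\in[0,1]$ so that
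\[
m_j(x)=p_je^{2\lambda_jx}+(1-p_j)e^{2(\lambda_j-2\pi)x}
\]
satisfies $m_j(\ell)=m_j(0)=1$. By convexity $m_j\le1$ on $[0,\ell]$, so $m_j''\le16\pi^2$. Directly from the definition of $B_g$,
\[
p_jB_g(w_j^+;x)+(1-p_j)B_g(w_j^-;x)=m_j(x)B_g(v_j;x)+\tfrac12m_j'(x)\int_0^1|v_j|^2dy.
\]
Sum \eqref{levipos} over the $w_j^\pm$ with these weights. By \eqref{timeder} and \eqref{trace},
\[
0\le\del_t\mc A(u)+\tfrac12\sum_j\big(m_j'(\ell)-m_j'(0)\big)\le\del_t\mc A(u)+8\pi^2n\ell.\qedhere
\]
\end{proof}

\subsection{Contraction}

\begin{thm}[Contraction principle]\label{t:contraction}
Along any flow of triples on a compact complex manifold, $\Lambda(\p_t)$ is nonincreasing.
\end{thm}
\begin{proof}
Suppose not. After shifting time, there are $t_*,\varepsilon>0$ and $u_*:A_{\ell_*}\to M$ with
\[
-\ell_*\mc A_{\p_{t_*}}(u_*)>\Lambda(\p_0)+\varepsilon t_*.
\]
Passing to a cover of the annulus, we may assume $8\pi^2n(2\ell_*)^2<\varepsilon$. Choose a smooth function $\psi\ge0$ on $(\ell_*/2,2\ell_*)$ which vanishes at $\ell_*$ and tends to infinity at both ends. Consider
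\[
\Psi(t,\ell,u)=-\ell\mc A_{\p_t}(u)-\varepsilon t-\psi(\ell),\qquad 0\le t\le t_*.
\]

\emph{The supremum is attained.} Take a maximizing sequence $(t_k,\ell_k,u_k)$. By \eqref{coercive} the areas are bounded, and we may assume that $t_k\to t$ and $\ell_k\to\ell\in(\ell_*/2,2\ell_*)$. By Lemma \ref{l:eps}, a subsequence of the $u_k$ converges smoothly on compact subsets of $A_\ell$ minus a finite set. The limit extends to a holomorphic map $u$ on $A_\ell$. Choose the circle $\{x=c\}$ to avoid the finite set. Fatou's lemma then gives $\mc A_{\p_t}(u)\le\liminf\mc A_{\p_{t_k}}(u_k)$, so $(t,\ell,u)$ is a maximum. As the maximum exceeds $\Lambda(\p_0)$, we have $t>0$.

\emph{The map $u$ is Lipschitz.} Remove from $A_\ell$ a closed half-disc of small radius $r$ centered at a boundary point $q$, say on $\{x=0\}$. The remaining domain is conformal to some $A_{\ell'}$ with $\ell'\le\ell$, and $1/\ell'$ is its capacity. Use the test function $\eta x/\ell$, where $\eta$ vanishes within distance $r$ of $q$, equals $1$ beyond distance $2r$, and has gradient $O(1/r)$. This gives $\ell'\ge\ell-Cr^2$.

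Restricting $u$ lowers $\mc A$ by exactly the $\omega_0$-area $E_r$ of the half-disc. Maximality therefore gives
\[
\ell'E_r\le(\ell'-\ell)\mc A_{\p_t}(u)+\psi(\ell')-\psi(\ell)\le Cr^2,
\]
with $C$ independent of $q$ and $r$. The same holds along $\{x=\ell\}$. Apply Lemma \ref{l:eps} on the disc of radius $d(\zeta)$ about a point $\zeta$ near the boundary. We get $|u'(\zeta)|\le C$.

\emph{Conclusion.} The map $u$ minimizes $\mc A_{\p_t}$ on $A_\ell$. Since $t>0$, Proposition \ref{p:heat} yields
\[
0\le\del_t\Psi\le8\pi^2n\ell^2-\varepsilon<0,
\]
a contradiction.
\end{proof}

\section{Uniqueness of pluriclosed solitons}\label{s:PC}

Fix a soliton $(\hat\omega,f)$ with vector field $V$, and let $\phi_t$ be the flow of $-V$. Then $\phi_t^*\hat\omega$ solves pluriclosed flow. Adjoints are taken with respect to $\mu=e^{-f}dV_{\hat g}$. We write $\equiv$ for equality modulo exact one-forms, and measure a class by its representative orthogonal to the exact forms. Set
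\[
\omega_a=\hat\omega+(da)^{1,1},\qquad\mc X=\{a\in\Omega^1/d\Omega^0:\ \omega_a>0\},
\]
with the $C^\infty$ topology, and put $\Lambda(a,a')=\Lambda(\omega_a,\omega_{a'},a'-a)$. On $\mc X$ we consider the equation
\begin{equation}\label{gauged}
\del_ta=R(a):=b(\hat\omega,\omega_a)+\LL_Va.
\end{equation}
It says exactly that $(\phi_t^*\hat\omega,\phi_t^*\omega_a,\phi_t^*a)$ is a flow of triples. So its solutions, written $\Phi_ta$, correspond to solutions of pluriclosed flow, and $R(0)=0$. By Theorem \ref{t:contraction},
\begin{equation}\label{mono}
t\mapsto\Lambda(\Phi_ta,\Phi_ta')\quad\text{is nonincreasing.}
\end{equation}

\begin{lemma}\label{l:compact}
Let $a_k\in\mc X$ have $\Lambda(0,a_k)\le C$. Suppose $\omega_{a_k}=\gamma_k^*\omega_k$, where $\gamma_k\in\Aut^0(M,J)$ and the $\omega_k$ lie in a compact set of metrics. Then, along a subsequence, $\gamma_k$ converges in $\Aut^0(M,J)$ and $a_k$ converges in $\mc X$.
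\end{lemma}
\begin{proof}
By Lemma \ref{l:basic}(4), the differentials of $\gamma_k^{\pm1}$ are bounded. So we may assume that $\gamma_k$ and $\omega_{a_k}$ converge smoothly. The operator $a\mapsto((da)^{1,1},d^*_fa)$ has injective symbol, since $(\xi\wedge a)^{1,1}=0$ forces $a\in\R\xi$. By elliptic estimates it suffices to bound $\|a_k\|_{C^0}$.

If these norms tend to infinity, a subsequence of $a_k/\|a_k\|_{C^0}$ converges to a form which is not exact. This form has negative integral on the core of some holomorphic annulus $u$. Then $\mc A(u)\to-\infty$ along the sequence, contradicting the bound on $\Lambda$.
\end{proof}

\subsection{Linear theory}

The next formula expresses linear stability; compare \cite{Lee1,Lee2}.

\begin{prop}\label{p:linear}
The operator $D^*D$ on one-forms preserves exact forms, and the linearization of $R$ at $0$ is $R'(a)\equiv-\frac12D^*Da$.
\end{prop}
\begin{proof}
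Let $a=2\Im\alpha$ and $F=da$, and write $F_{i\bar j}=\ii\dot g_{i\bar j}$ and $F_{ij}=-\ii\beta_{ij}$. In this paragraph $\N$ is the Chern connection, and we sum in a unitary frame. Since $\dot T_{ij\bar k}=\N_{\bar k}\beta_{ij}$, we have
\begin{align*}
2\dot\kappa_i&=\del_i\tr\dot g-2\N_{\bar j}\beta_{ij}+2T_{ij\bar p}\dot g_{p\bar j},\\
\N_j\dot g_{i\bar j}&=\del_i\tr\dot g-\N_{\bar j}\beta_{ij}+T_{ij\bar p}\dot g_{p\bar j}.
\end{align*}
Integration by parts takes the form $\int\N_{\bar k}X^{\bar k}d\mu=-2\int V_{\bar k}X^{\bar k}d\mu$. Pairing $F$ with the differential of a test form gives $d_f^*F=2\Im\xi$, where
\[
\xi_i=-\N_j\dot g_{i\bar j}+\N_{\bar j}\beta_{ij}+\tfrac12\beta_{pq}\overline{T_{pq\bar i}}-2\eta_i,\qquad\eta_i:=V_j\dot g_{i\bar j}-V_{\bar j}\beta_{ij}.
\]
Here $i_VF=2\Im\eta$. Adding these identities,
\[
2\dot\kappa_i+2\eta_i+\xi_i=T_{ij\bar p}\dot g_{p\bar j}+\tfrac12\beta_{pq}\overline{T_{pq\bar i}}.
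\]
Twice the imaginary part of the $(1,0)$-form on the right is $(H\lrcorner F)_\nu:=\frac12H_{\nu\rho\sigma}F^{\rho\sigma}$. As $\LL_Va\equiv i_VF$, we conclude that
\[
2R'(a)\equiv-d_f^*da+H\lrcorner\,da.
\]

Return to the Levi-Civita connection, so that $D_\nu a_\rho=\N_\nu a_\rho-\frac12H_{\nu\rho\sigma}a^\sigma$. Expanding and using $d_f^*H=0$ gives
\[
D^*Da=\N^*\N a+\tfrac14H^2(a)-H\lrcorner\,da.
\]
The weighted Bochner formula and \eqref{soliton} give $\N^*\N+\frac14H^2=d_f^*d+dd_f^*$. Thus $D^*Da=d_f^*da+dd_f^*a-H\lrcorner\,da$, and both claims follow.
\end{proof}

Let $\mathfrak p$ be the space of $D$-parallel vector fields. Each $Z\in\mathfrak p$ is Killing, and it is holomorphic by \eqref{Dbar}. So it preserves $\mu$ and commutes with $V$. Moreover $\N^BZ=k$ for $K=dZ^\flat=i_ZH$. Let $\psi_s$ be the flow of $Y=-\frac12JZ$, and put $c_s=\int_0^s\psi_r^*Z^\flat dr$. By \eqref{LY}, $\psi_s^*\hat\omega=\omega_{c_s}$.

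A pair $(\gamma,c)$ with $\gamma^*\hat\omega=\omega_c$ and $\gamma^*V=V$ acts on $\mc X$ by $a\mapsto\gamma^*a+c$. This action preserves $\Lambda$, and
\begin{equation}\label{equiv}
R(\gamma^*a+c)=\gamma^*R(a)+R(c).
\end{equation}
Apply this to $c_{s+r}=\psi_s^*c_r+c_s$ and differentiate at $r=0$. Since $R'(Z^\flat)\equiv0$, we find $R(c_s)\equiv0$.

Let $\mc G\subset\Aut^0(M,J)\times\Omega^1/d\Omega^0$ be the closure of the group generated by all the pairs $(\psi_s,c_s)$. Each $(\gamma,c)\in\mc G$ satisfies $\gamma^*\hat\omega=\omega_c$, $\gamma^*V=V$ and $R(c)\equiv0$. So $\mc G$ preserves $\Lambda$ and commutes with $\Phi_t$.

\subsection{Convergence of precompact trajectories}

\begin{thm}\label{t:converge}
Suppose $\Phi_ta_0$ exists for all $t\ge0$ and is precompact in $\mc X$. Then $\Phi_ta_0\to c$ as $t\to\infty$, for some $(\gamma,c)\in\mc G$.
\end{thm}
\begin{proof}
Let $\Omega$ be the closure of the trajectory, and $\mc S=\mc G\cdot\Omega$. Solutions starting in $\mc S$ exist for all time and stay in $\mc S$. By Lemma \ref{l:compact}, the sublevel sets of $\Lambda(0,\cdot)$ in $\mc S$ are compact. Let $a\in\mc S$ realize the minimum $\delta$. We claim that $\delta=0$.

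Let $Z^\flat$ be the orthogonal projection of $a$ to the kernel of $D^*D$, with associated forms $c_s$. Then
\[
e_t:=\|e^{-tD^*D/2}a-Z^\flat\|_{C^1}\to0\quad\text{as }t\to\infty.
\]
Fix $t$. For small $\epsilon$, the solution starting at $\epsilon a$ exists up to time $t$ and depends smoothly on $\epsilon$. Proposition \ref{p:linear} and $c_\epsilon=\epsilon Z^\flat+O(\epsilon^2)$ give
\[
\|\Phi_t(\epsilon a)-c_\epsilon\|_{C^1}\le\epsilon e_t+C_t\epsilon^2.
\]
By Lemma \ref{l:basic}(3) and \eqref{mono},
\[
\Lambda(\Phi_t(\epsilon a),\Phi_ta)\le\Lambda(\epsilon a,a)\le(1-\epsilon)\delta.
\]
On the other hand $\Lambda(c_\epsilon,\Phi_ta)\ge\delta$, because $(\psi_\epsilon,c_\epsilon)^{-1}$ carries this pair to $0$ and a point of $\mc S$. All the $\Phi_ta$ lie in one compact sublevel set. So Lemma \ref{l:basic}(1) applies with a constant $C$ independent of $t$, and
\[
\delta\le(1-\epsilon)\delta+C(\epsilon e_t+C_t\epsilon^2).
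\]
Divide by $\epsilon$, let $\epsilon\to0$, and then let $t\to\infty$. This gives $\delta=0$.

Thus $0\in\mc S$, so $\Omega$ contains a point $c$ with $(\gamma,c)\in\mc G$. As $c$ is stationary, $\Lambda(c,\Phi_ta_0)$ is nonincreasing, and its infimum is zero. By Lemma \ref{l:basic}(2), every limit point of the trajectory equals $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:PC}]
Take $\hat\omega=\omega_0$ and write $\omega_1=\omega_{a_1}$. Let $\phi'_t$ be the flow of $-V_1$, where $V_1$ is the soliton field of $\omega_1$. Then $\Phi_ta_1$ exists for all time, with metric $\gamma_t^*\omega_1$, where $\gamma_t=\phi'_t\circ\phi_{-t}$. By \eqref{mono}, $\Lambda(0,\Phi_ta_1)$ is bounded. By Lemma \ref{l:compact}, the trajectory is precompact, and $\gamma_{t_k}\to\gamma_\infty$ for some sequence $t_k\to\infty$. Theorem \ref{t:converge} gives $\gamma_\infty^*\omega_1=\omega_c=\gamma^*\omega_0$.
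\end{proof}

\section{Uniqueness of generalized K\"ahler-Ricci solitons}\label{s:GK}

Let $(g,I,J)$ be GK, with Poisson tensor $\sigma=\frac12[I,J]g^{-1}$. All earlier notation refers to $J$. In particular $D$ is the Bismut connection of $I$, so $DI=0$. Following \cite{GS}, two GK structures lie in the same \emph{generalized K\"ahler class} if they are joined by a path with $J$ fixed and
\begin{equation}\label{canonical}
\del_s\omega_J=K^{1,1}_J,\qquad\del_sI=-\sigma K,
\end{equation}
where $K=K_s$ is a smooth family of exact two-forms of type $(1,1)$ for $I_s$. Such paths preserve $\sigma$. The flow construction of \cite{ASU} is the case $K=-dd^c_I\varphi_s$.

To keep track of $I$ we use the identification of holomorphic Courant algebroids from \cite{GJS}, in the following concrete form. Along any path of metrics with $\del_s\omega=K^{1,1}$, define the \emph{transport} $U_s$ of $TM\otimes\C$ by
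\[
\del_sU=NU,\qquad U_0=\mathrm{Id},\qquad N=\tfrac12(J-\ii)k.
\]
Since $NX=-\ii(kX)^{0,1}$, differentiating in $s$ verifies that, for $W\in T^{1,0}$,
\begin{equation}\label{transport}
(U_sX)^{1,0}=X^{1,0},\qquad g_s(U_sX,W)=g_0(X,W)-\ii F(X^{1,0},W),
\end{equation}
where $F=\int_0^sK$. So the transport depends only on $g_0$ and $F$. Write $U_a$ for the transport from $\hat g$ with $F=da$, and $U\cdot S=USU^{-1}$.

\begin{lemma}\label{l:transport}
\begin{enumerate}
\item Along a path \eqref{canonical} we have $U_s\cdot I_0=I_s$.
\item For a GKRS, along $\phi_t^*\omega$ with $K=-\phi_t^*\rho_B$, we have $U_t\cdot I=\phi_t^*I$. Also $\LL_{JV}I=0$.
\item For $Z\in\mathfrak p$ and a $D$-parallel endomorphism $S$, we have $U_{c_s}\cdot S=\psi_s^*\big(e^{\ii s\LL_Z/2}S\big)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), $k$ commutes with $I$, so $[N,I]=\frac12[J,I]k=-\sigma K$. Next, if $\N^BY=-\frac12Jk$ and $DS=0$, then \eqref{LS} gives
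\begin{equation}\label{NS}
[N,S]=\LL_YS-\tfrac{\ii}2[k,S].
\end{equation}
For (2), take $Y=-V$ and $K=-\rho_B$, using Lemma \ref{l:soliton}. By \eqref{pair} and $DI=0$, the form $\rho_B$ has type $(1,1)$ for $I$. So $[k,I]=0$ and $[N,I]=\LL_{-V}I$. Since $\N^B(JV)=-\frac12k$, also $\LL_{JV}I=0$. For (3), take $Y=-\frac12JZ$ and $K=dZ^\flat$. Then $\LL_ZS=-[k,S]$ is again parallel, and \eqref{NS} integrates to the stated formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:GK}]
Take $\hat g=g_0$, and let $da_1=\int K_s\,ds$ along a path joining the two structures. Then $\omega_1=\omega_{a_1}$ and $I_1=U_{a_1}\cdot I_0$. Use the notation from the proof of Theorem \ref{t:PC}. Since transport depends only on the total two-form, Lemma \ref{l:transport}(2), applied to both solitons, gives $U_{\Phi_ta_1}\cdot I_0=\gamma_t^*I_1$. In the limit,
\begin{equation}\label{limit}
\gamma_\infty^*g_1=\gamma^*g_0,\qquad\gamma_\infty^*I_1=U_c\cdot I_0,\qquad(\gamma,c)\in\mc G.
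\end{equation}

Let $\mc E$ be the finite-dimensional space of real $D$-parallel endomorphisms. The identity component of the group of holomorphic isometries of $g_0$ acts orthogonally on $\mc E$. Let $\mathsf K$ be its image, with Lie algebra $\mathfrak k$. The complexification $\mathsf K^\C=\mathsf K\exp(\ii\mathfrak k)$ is a closed subgroup of $\mathrm{SL}(\mc E\otimes\C)$.

For each $(\gamma,c)\in\mc G$ there is $q\in\mathsf K^\C$ such that $U_c\cdot S=\gamma^*(qS)$ for all $S\in\mc E\otimes\C$. Indeed, this holds for the generators by Lemma \ref{l:transport}(3). It passes to products because $U_{\gamma^*c'+c}=(\gamma^*U_{c'})U_c$, and to limits because $\mathsf K^\C$ is closed.

For the element in \eqref{limit}, write $q=q_0e^{\ii\xi}$ with $q_0\in\mathsf K$ and $\xi\in\mathfrak k$. As $I_1$ is real, so is $e^{\ii\xi}I_0$. Hence $e^{2\ii\xi}I_0=I_0$. Since $\ii\xi$ is Hermitian, this forces $\xi I_0=0$. So $qI_0=\gamma'^*I_0$ for a holomorphic isometry $\gamma'\in\Aut^0(M,J)$ of $g_0$, and
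\[
\gamma_\infty^*(g_1,I_1)=\gamma^*\gamma'^*(g_0,I_0).
\]
The resulting automorphism preserves $\sigma$, which is the Poisson tensor of both structures.
\end{proof}

The next statement contains \cite[Theorem 1.1]{ASU}, where our $JV$ is denoted $X_J$.

\begin{prop}[Rigidity of solitons]\label{p:rigid}
Let $(g_s,I_s,J)$ be a path of GKRS given by the flow construction, with potentials $\varphi_s$ invariant under the field $JV$ of $g_0$. Then the path is constant.
\end{prop}
\begin{proof}
Write $\omega_s=\omega_{a_s}$ with $\dot a_s=-d^c_{I_s}\varphi_s$. The whole path is $JV$-invariant, so $V$ commutes with the soliton field $V_s$. The metric of $\Phi_ta_s$ is therefore $\gamma_t^*\omega_s$ for a one-parameter group $\gamma_t$. Its limit $\omega_c$ is $\gamma_t$-invariant, so
\[
\sup|\omega_s-\omega_c|_{\omega_c}=\sup|\gamma_t^*\omega_s-\omega_c|_{\omega_c}\to0.
\]
Thus $\omega_s=\omega_c$ and $V_s=V$. As we may restart at any $s$, it suffices to show that $d\dot a=0$ at $s=0$.

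Since $V_s=V$, we have $(dR(a_s))^{1,1}=0$. So the $JV$-invariant form $e=D^*D\dot a$ satisfies $(de)^{1,1}=0$. It follows that
\[
R'(e)\equiv i_Vde=-d^c\big(e(JV)\big),\qquad dd^c\big(e(JV)\big)=-\LL_V(de)^{1,1}=0.
\]
Hence $e(JV)$ is constant and $(D^*D)^2\dot a\equiv0$. By self-adjointness, $\dot a\equiv Z^\flat$ for some $Z\in\mathfrak p$. Both $Z$ and $IZ$ lie in $\mathfrak p$, so they preserve $\mu$. Therefore
\[
\int|Z|^2d\mu=\int\dot a(Z)\,d\mu=\int d\varphi(IZ)\,d\mu=0.\qedhere
\]
\end{proof}

\section{Convergence of pluriclosed flow on Hopf surfaces}

We use two known results on pluriclosed flow. Let $\square=\del_t-g^{i\bar j}\del_i\del_{\bar j}$, and let $U_t$ be the transport along the flow, with $K=-\rho_B$. By \eqref{pair}, $D^{0,1}$ makes $TM\otimes\C$ a holomorphic bundle. The maps $U_t$ preserve this structure and the complex bilinear form $g$.

First, the Hermitian metrics $G_t(s,s)=|U_ts|^2_{g_t}$ evolve by Hermitian Yang-Mills flow with respect to $g_t$ \cite[\S5]{GJS}. Consequently every nonvanishing local holomorphic section satisfies
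\begin{equation}\label{schwarz}
\square\log|U_ts|^2\le0.
\end{equation}
Second, suppose $G_t$ is uniformly equivalent to a fixed such metric on a time interval of length at most one. Then all derivatives of $G_t$ are bounded, away from the initial time, in terms of the equivalence constant and the fixed metric (\cite[Theorem 4.2]{JS}, \cite[\S5]{GJS}).

\begin{proof}[Proof of Theorem \ref{t:Hopf}]
Let $M'=(\C^2\setminus0)/\la(\alpha,\beta)\ra$ be the diagonal cover. On $M'$ the groups $H^{1,1}_A$ and $H^{2,1}_{\bar\del}$ are one-dimensional. An Aeppli class is detected by the area of an elliptic curve. So we can scale the soliton $\hat\omega$ of \cite{S19} to be cohomologous to the initial metric on $M'$, and hence, by averaging, on $M$. Write the flow as $\omega_t=\phi_t^*\omega_{a(t)}$. By \eqref{mono}, $\Lambda(0,a(t))\le C$. Here and below, constants are independent of $t$.

\emph{Step 1: a holomorphic frame.} Let $\Theta=dz_1\wedge dz_2/(z_1z_2)$. Choose a function $\chi$ on $M'$ equal to $0$ near $\{z_1=0\}$ and to $1$ near $\{z_2=0\}$. The smooth form $\bar\del\chi\wedge\Theta$ is not $\bar\del$-exact. Otherwise $\chi\Theta$ would differ by a smooth form from an invariant form $q\,dz_1\wedge dz_2/z_2$ with $q$ entire. Invariance forces $q=0$, whereas $\chi\Theta$ has a pole.

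Thus the torsion of $\hat\omega$ is $T_{ik\bar j}=\del_{\bar j}\Xi_{ik}$ off the axes, where $\Xi-\nu\chi\Theta$ is a smooth $(2,0)$-form on $M'$ for some $\nu\in\C$. We have $\nu\neq0$, since otherwise $M'$ would be symplectic. For $X_{ij}=z_i\del_j$ define
\[
s_{1j}=X_{1j}-\big(i_{X_{1j}}(\Xi-\nu\Theta)\big)^\sharp,\qquad s_{2j}=X_{2j}-\big(i_{X_{2j}}\Xi\big)^\sharp.
\]
These sections are smooth on $\C^2\setminus0$, and holomorphic by \eqref{Dbar}. Their only nonzero bilinear pairings are $g(s_{11},s_{22})=\nu$ and $g(s_{12},s_{21})=-\nu$, so they form a frame. The sections $s_{11}$ and $s_{22}$ descend to $M'$. The deck transformation multiplies $s_{12}$ and $s_{21}$ by reciprocal constants. Transport the frame by $U_{a(0)}$ and then along $\omega_t$, keeping the same names.

\emph{Step 2: uniform charts.} Solve $\square h=0$ with $h(0)=\log|s_{21}|^2$, where $h-h(0)$ descends to $M'$. By \eqref{schwarz} and the maximum principle, the frame
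\begin{equation}\label{goodframe}
s_{11},\quad s_{22},\quad e^{-h/2}s_{21},\quad e^{h/2}s_{12}
\end{equation}
is bounded. Its bilinear pairings are constant, so its dual frame is bounded too. For $\xi\in\Lambda^{1,0}$ we have $g(\xi^\sharp,s_{ij})=\xi(X_{ij})$. Hence $|\xi|^2$ is uniformly comparable to $(e^h|z_1|^2+|z_2|^2)(e^{-h}|\xi_1|^2+|\xi_2|^2)$, that is,
\begin{equation}\label{model}
g_t\asymp\frac{e^h|dz_1|^2+|dz_2|^2}{e^h|z_1|^2+|z_2|^2}.
\end{equation}
Up to the diffeomorphisms generated by $\frac12\theta^\sharp$, the flow is $\del_tg=-\Rc+\frac14H^2$ and $\square=\del_t-\frac12\Delta_g$ \cite{ST2}. Bochner's formula thus gives
\[
\square|dh|^2=-|\N^2h|^2-\tfrac14H^2(\N h,\N h)\le0,
\]
so $|dh|_{g_t}\le C$.

Given a point $p$ and a time, rescale $z_1$ and $z_2$ so that \eqref{model} holds with $h-h(p)$ in place of $h$, and $|p|=1$. Where $|z-p|\le\frac12$ and $|h-h(p)|\le1$, the metric is comparable to the Euclidean one. So there $h$ has bounded Euclidean gradient. These inequalities therefore hold on a ball of uniform radius about $p$, and $g_t$ has $C$-charts.

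\emph{Step 3: comparison with the soliton.} Lemma \ref{l:basic}(4) now gives $g_t\asymp\phi_t^*\hat g$. Steps 1 and 2 apply also to the flow $\phi_t^*\hat\omega$, with a function $\hat h$. Comparing the two versions of \eqref{model} yields $|h-\hat h|\le C$. The transport $\phi_t^*U_{a(t)}$ carries the $s_{ij}$ of the soliton flow to those of $\omega_t$. By the bounds on \eqref{goodframe}, $U_{a(t)}$ and its inverse are uniformly bounded.

Apply the regularity theorem on unit time intervals, pulling back by $\phi_{-t_0}$ on the interval starting at $t_0$. It shows that the flow exists for all time, and that $\omega_{a(t)}$ stays in a compact set of metrics. By Lemma \ref{l:compact}, $a(t)$ is precompact. Theorem \ref{t:converge} gives $\phi_{-t}^*\omega_t=\omega_{a(t)}\to\gamma^*\hat\omega$.
\end{proof}

Generalized K\"ahler-Ricci flow with $J$ fixed is a special case of pluriclosed flow, so its metrics converge in the same way.

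\section{The dynamics in a generalized K\"ahler class}

We close with two questions which the results above do not answer. By Theorem \ref{t:converge}, a soliton attracts every precompact trajectory in its Aeppli class, up to automorphisms. We have proved the required estimates only on surfaces.

\begin{question}
If an Aeppli class contains a soliton, does pluriclosed flow starting in this class always exist globally and stay precompact in the soliton gauge?
\end{question}

Theorem \ref{t:GK} identifies two solitons by an automorphism, and Proposition \ref{p:rigid} excludes nonconstant paths of them in the invariant class of \cite{ASU}. This leaves room for a discrete ambiguity, similar to a flux group.

\begin{question}
Can the invariant Hamiltonian class of a GKRS contain a different, necessarily isomorphic, GKRS?
\end{question}

\end{document}
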